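\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,bbm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{op}{Open Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\Piv}{\mathrm{Piv}}

\title[Sharpness for sequential adsorption]{Sharpness of the Percolation Transition for Random Sequential Adsorption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In random sequential adsorption, particles arrive at random positions and are kept if they overlap no particle kept before. We prove that the percolation transition of this process is sharp, in every dimension and for arbitrary bounded shapes, on the lattice and in the continuum. Before the critical time, the radius and the size of a cluster have exponential tails. After it, the percolation probability grows at least linearly. The result extends to cooperative adsorption and to general local exclusion rules.
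\end{abstract}

\maketitle

\section{Introduction and Main Result}

Random sequential adsorption (RSA) is the basic model of irreversible deposition. Particles, such as balls in $\R^d$ or rods of $k$ sites in $\Z^d$, arrive according to a Poisson process in space and time. A particle that overlaps one already deposited is discarded, and any other particle stays forever. Deposited particles that are in contact form clusters, and one asks when an infinite cluster appears. We refer to Evans \cite{Evans} for the physics literature and to Penrose \cite{Penrose} for the infinite-volume theory.

We use a formulation that treats all shapes at once. Let $d\geq 2$ and let $M$ be a standard Borel probability space of marks. A \emph{particle} is an element $a=(z,m)$ of $\Z^d\times M$, and $z$ is called its \emph{cell}. Let $\mu$ be the product of counting measure and the law of the mark. We write $\|\cdot\|$ for the $L^\infty$-norm. Cells $y,z$ are \emph{neighbours} if $\|y-z\|\leq1$, and two particles are \emph{close} if their cells are neighbours. A \emph{sequential adsorption model} consists of the following data, all measurable and invariant under translations of $\Z^d$.
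\begin{enumerate}
\item A family of \emph{forbidden} sets, each a nonempty finite set of pairwise close particles. A set of particles with no forbidden subset is a \emph{packing}. We assume that a packing has at most $K$ particles in each cell, for some $K<\infty$. A particle, or a set of particles, \emph{fits} in a packing $A$ if it is disjoint from $A$ and adding it to $A$ gives a packing.
\item Rates $r(a,A)\in[0,1]$ that depend on $A$ only through the particles close to $a$. We assume that $r(a,A)=0$ if $a$ does not fit in $A$, and that $r(a,A)\geq r_0$ if it does, for some $r_0>0$.
\item A symmetric \emph{contact} relation, which holds only between close particles.
\end{enumerate}
The process $(A_t)_{t\geq0}$ starts from $A_0=\emptyset$, and a particle $a$ is added at rate $r(a,A_t)\mu(\dd a)$.

Ordinary RSA is the case in which the forbidden sets are the overlapping pairs and $r_0=1$. To see this, divide $\R^d$ or $\Z^d$ into cubes that are large compared with the particles and with the contact distance. The mark records the shape of the particle, its orientation and its position in the cube. In the continuum, $K$ is finite as soon as every shape contains a ball of a fixed radius. No convexity or symmetry is required, and mixtures of shapes are allowed. Nonconstant rates give cooperative sequential adsorption.

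The \emph{clusters} of a packing are its connected components under the contact relation. For $n\geq1$, let
\[
\theta_n(t):=\PP\big(\text{a cluster of $A_t$ meets both the cell $0$ and a cell $z$ with }\|z\|\geq n\big).
\]
Then $\theta(t):=\lim_n\theta_n(t)$ is the probability that an infinite cluster meets the cell $0$. The critical time is
\[
t_c:=\inf\{t\::\:\theta(t)>0\}.
\]
We will see that $t_c>0$. Whether $t_c$ is finite depends on the shapes and on the contact relation. Our main result is the following.

\begin{thm}\label{thm}
Consider a sequential adsorption model in dimension $d\geq2$.
\begin{enumerate}
\item For every $t<t_c$ there exists $c_t>0$ such that $\theta_n(t)\leq\exp(-c_tn)$ for all $n\geq1$.
\item If $t_c<\infty$, there exists $c>0$ such that $\theta(t)\geq c(t-t_c)$ for all $t\in[t_c,t_c+1]$.
\end{enumerate}
\end{thm}

For Bernoulli percolation, this is the theorem of Menshikov \cite{Menshikov} and of Aizenman and Barsky \cite{AB}. Duminil-Copin, Raoufi and Tassion \cite{DRT,DRTVoronoi} extended it to several dependent models by means of the OSSS inequality \cite{OSSS}, and we follow their scheme. Their models are increasing functions of independent variables, or have monotonic laws. RSA lacks this structure: an extra arrival blocks later particles, whose absence lets still later ones in, and this cascade has no bounded range.

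For RSA on $\Z^2$ with nearest neighbour exclusion, percolation in the final state was studied by Penrose and Rosoman \cite{PR} and by Daniels and Penrose \cite{DP}. They use planarity, and a monotonicity that comes from the bipartite structure of the lattice. The result closest to ours is due to Hartarsky and Silva \cite{HS}. They prove subcritical exponential decay for constrained-degree percolation, in which the edges of $\Z^d$ are opened in random order subject to a bound on the degrees. Up to a time change, this is a sequential adsorption model. Their proof combines the OSSS inequality with a combinatorial modification of paths, designed for that model, in the spirit of Aizenman and Grimmett \cite{AG}. We know of no earlier sharpness theorem for RSA of balls or rods in dimension three or more.

Modifications of paths are delicate even for Bernoulli percolation \cite{BBR}, and it is not clear how to perform them for general hard shapes. Our proof avoids them. Suppose that a cascade changes $m$ particles and thereby creates a connection. By the length--width inequality of Moore and Shannon \cite{MS}, either $\sqrt m$ of the new particles already suffice for the connection, or the removal of $\sqrt m$ of them destroys it. Changing that many particles costs a factor $\exp(O(\sqrt m\log m))$. This is affordable, because the size of a cascade has an exponential tail even when we condition on the packing.

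Theorem \ref{thm} identifies $t_c$ with the threshold seen in finite volume. Indeed, the probability that a cluster crosses the annulus $\{n\leq\|z\|\leq2n\}$ tends to $0$ for $t<t_c$ by a union bound, and it tends to $1$ for $t>t_c$ by ergodicity. The theorem also controls the number of particles in a cluster.

\begin{cor}[Cluster size]\label{cor}
For every $t<t_c$ there exist $c,C>0$ such that, for all $n\geq1$,
\[
\PP(\text{a cluster of $A_t$ with at least $n$ particles meets the cell }0)\leq C\exp(-cn).
\]
\end{cor}

Two questions are left open by our method. First, our constants degenerate as $t\to\infty$, so we obtain nothing about the jammed packing $A_\infty:=\bigcup_tA_t$. There, the natural parameter is the contact distance.
\begin{op}
For the jammed RSA packing of balls in $\R^d$, is the percolation transition in the contact distance sharp?
\end{op}
Second, we give no bound on the finite clusters after the critical time.
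\begin{op}
For $t>t_c$, does the radius of a finite cluster of $A_t$ have an exponential tail?
\end{op}

Section \ref{sec:prelim} constructs the process and bounds the size of cascades. Theorem \ref{thm} is proven in Section \ref{sec:proof}, and Corollary \ref{cor} in Section \ref{sec:cor}.

\section{Preliminaries}\label{sec:prelim}

Let $\omega$ be a Poisson process of \emph{arrivals} $(a,s,u)$, where $a$ is a particle, $s>0$ is a time and $u\in[0,1]$, with intensity $\mu(\dd a)\,\dd s\,\dd u$. The arrival $(a,s,u)$ is \emph{accepted}, and $a$ is added at time $s$, if $u<r(a,A_{s-})$. Otherwise it is \emph{rejected}. When we study $A_t$, we only consider arrivals up to time $t$.

A \emph{chain} of length $k$ is a sequence of $k$ arrivals with increasing times, in which consecutive particles are close. The expected number of chains of length $k$ that end in a given cell is at most
\begin{equation}\label{eq:chain}
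(3^dt)^k/k!.
\end{equation}
Hence only finitely many arrivals lie on chains that end in a given cell $y$. This set of arrivals contains, with each of its members, all earlier close arrivals. It therefore determines the particles of $A_t$ in $y$, and the process is well defined. This construction is standard; see \cite{Penrose}.

Counting sequences of $n+1$ distinct, consecutively close arrivals, in any order of time, gives
\begin{equation}\label{eq:small}
\theta_n(t)\leq(3^dt)^{n+1}.
\end{equation}
In particular, $t_c\geq3^{-d}$.

Until Section \ref{sec:ode}, we replace $\Z^d$ by the torus $(\Z/N\Z)^d$, with the same local rules, and $\|\cdot\|$ denotes the distance to $0$ in the torus. We fix $T\geq1$ and $t\in[1/T,T]$. Constants may depend on $d$, $K$, $r_0$ and $T$, but not on $t$ or $N$. The constants $c$ and $C$ may change from line to line. We take $N$ to be a large multiple of the constant $\ell$ chosen in the proof of Lemma \ref{lem:cascade}.

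Define a measure $\Lambda$ on packings by
\[
\int F\,\dd\Lambda:=\sum_{k\geq0}\frac1{k!}\int F(\{a_1,\dots,a_k\})\,\mu(\dd a_1)\cdots\mu(\dd a_k),
\]
where the integral is over $k$-tuples of distinct particles that form a packing. Expanding both sides shows that, for measurable $F\geq0$,
\begin{equation}\label{eq:split}
\int\sum_{D\subseteq A}F(A\setminus D,D)\,\Lambda(\dd A)=\iint F(B,D)\,\one\{D\text{ fits in }B\}\,\Lambda(\dd B)\Lambda(\dd D).
\end{equation}

Let $\omega^*$ be an independent copy of $\omega$. We call an arrival \emph{spare} if it is a rejected arrival of $\omega$ or any arrival of $\omega^*$. From now on we record only the particle and the time of an arrival. The next lemma rests on an explicit density, which for RSA of balls appears in Huber and Wolpert \cite{HW}.

\begin{lem}\label{lem:density}
There exists a constant $\gamma\geq1$ such that the following hold.
\begin{enumerate}
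\item The law of $A_t$ has a density $w$ with respect to $\Lambda$, and whenever $D$ fits in $B$,
\[
\gamma^{-|D|}w(B)\leq w(B\cup D)\leq\gamma^{|D|}w(B).
\]
\item Let $\rho:=\gamma\sum_{a\in A_t}\delta_a\otimes\dd s$ and $\sigma:=2\mu\otimes\dd s$, with $s\in[0,t]$. For all $i,j\geq0$ and measurable $F\geq0$,
\[
\E\Big[\sum F(x_1,\dots,x_i,y_1,\dots,y_j)\,\Big|\,A_t\Big]\leq\int F\,\dd\rho^{\otimes i}\,\dd\sigma^{\otimes j},
\]
where the sum is over distinct accepted arrivals $x_1,\dots,x_i$ of $\omega$ and distinct spare arrivals $y_1,\dots,y_j$.
\end{enumerate}
\end{lem}

\begin{proof}
On the torus, $(A_s)$ is a Markov jump process with bounded rates. For a packing $A$ with deposition times $\mathbf s=(s_a)_{a\in A}\in[0,t]^A$, write $A^{<s}:=\{a\in A:s_a<s\}$. The joint density of $A_t$ and its deposition times, with respect to $\Lambda(\dd A)\,\dd\mathbf s$, is
\[
q(A,\mathbf s)=\prod_{a\in A}r(a,A^{<s_a})\,\exp\Big(-\int_0^t\!\!\int r(b,A^{<s})\,\mu(\dd b)\,\dd s\Big).
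\]
Every factor of the product lies in $[r_0,1]$, since subsets of packings are packings. Removing one particle $a$ affects at most $3^dK$ factors, and changes the exponent by at most $3^dT$. So it changes $q$ by a factor between $e^{-\kappa}$ and $e^{\kappa}$, where $\kappa:=3^d(T+K\log(1/r_0))$. Set $\gamma:=Te^{2\kappa}$. Integrating over the times gives (1) for $|D|=1$, and the general case follows by induction.

By the same bound, the conditional density of $s_a$, given $A_t$ and all other deposition times, is at most $e^{2\kappa}/t\leq\gamma$. Hence, given $A_t$, any $i$ deposition times have joint density at most $\gamma^i$. Rejections occur at rate $(1-r(b,A_{s-}))\mu(\dd b)$ and do not affect the packing. So, given the whole path $(A_s)_{s\leq t}$, the spare arrivals form a Poisson process with intensity at most $\sigma$. Taking the expectation first over this process, and then over the deposition times, gives (2).
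\end{proof}

The spatial part of $\rho+\sigma$ gives each cell mass at most $\lambda:=\gamma K+2$. We thus obtain a conditional version of \eqref{eq:chain}: for every cell $y$,
\begin{equation}\label{eq:condchain}
\PP(\text{a chain of length $k$ of $\omega$ ends in }y\mid A_t)\leq(3^d\lambda T)^k/k!.
\end{equation}

Let $\omega_z$ denote the arrivals in the cell $z$, and let $\omega^z$ be obtained from $\omega$ by replacing $\omega_z$ with $\omega^*_z$. Consider the chains of $\omega$ that start in a neighbour of $z$ and avoid $z$. Let $W_z$ consist of $z$ and the cells visited by these chains. The set $W_z$ is connected, and it is the same for $\omega$ and for $\omega^z$. We claim that
\begin{equation}\label{eq:disagree}
A_t(\omega)\text{ and }A_t(\omega^z)\text{ agree outside }W_z.
\end{equation}
Indeed, suppose that an arrival outside $z$ is accepted in exactly one of the two processes. Then some earlier close arrival is also accepted in exactly one of them. Going back in this way we must reach the cell $z$, and the arrivals met before reaching it form a chain of the required kind.

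The next lemma says that $W_z$ is small, even given the packing and a few spare arrivals.

\begin{lem}\label{lem:cascade}
There exist $\alpha,C>0$ such that, for every cell $z$, all $m\geq1$ and $j\geq0$, and every measurable function $G\geq0$ of $j$ particles,
\[
\E\Big[\one\{|W_z|\geq m\}\sum G(a_1,\dots,a_j)\,\Big|\,A_t\Big]\leq C^{j+1}e^{-\alpha m}\int G\,\dd\mu^{\otimes j}.
\]
The sum is over $j$-tuples of distinct spare arrivals, whose particles are $a_1,\dots,a_j$. The function $G$ may depend on $A_t$. In particular, $\PP(|W_z|\geq m\mid A_t)\leq Ce^{-\alpha m}$.
\end{lem}

\begin{proof}
Choose $\ell$ so large that $\eta:=\ell^d(3^d\lambda T)^\ell/\ell!$ satisfies $9^d\eta^{1/5^d}\leq e^{-1}$. Tile the torus by blocks of $\ell^d$ cells. The \emph{neighbourhood} of a block consists of that block and the $3^d-1$ blocks around it.

Let $h:=\lceil m/\ell^d\rceil$. If $|W_z|\geq m$, there is a connected set $\Gamma$ of $h$ blocks, all meeting $W_z$, that contains the block of $z$. There are at most $9^{dh}$ candidates for $\Gamma$. A block of $\Gamma$ whose neighbourhood does not contain $z$ is at distance more than $\ell$ from $z$. Therefore a chain of length $\ell$ ends in that block, and this chain stays in its neighbourhood.

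Fix $\Gamma$ and $a_1,\dots,a_j$. Discard the blocks of $\Gamma$ whose neighbourhood contains $z$ or the cell of some $a_i$. This removes at most $3^d(j+1)$ blocks. From the remaining ones, a fixed greedy rule selects
\[
g:=\max\{0,\lceil h/5^d\rceil-j-1\}
\]
blocks with disjoint neighbourhoods. The $g$ chains that end in these blocks are disjoint from each other and from the $j$ given arrivals. The chains of length $\ell$ that end in one block have $(\rho+\sigma)^{\otimes\ell}$-measure at most $\eta$. We sum over $\Gamma$ and over the chains, and apply Lemma \ref{lem:density}(2). This bounds the conditional expectation by
\[
9^{dh}\eta^{g}(2T)^j\int G\,\dd\mu^{\otimes j}\leq e^{-h}\eta^{-j-1}(2T)^j\int G\,\dd\mu^{\otimes j}.
\]
The lemma follows with $\alpha:=\ell^{-d}$.
\end{proof}

Finally, we recall the OSSS inequality. Let $F$ be a $\{0,1\}$-valued function of the finitely many independent variables $\omega_z$. A decision tree $\mathcal T$ for $F$ reveals these variables one at a time, choosing the next one on the basis of those already seen, and stops at a moment when $F$ is determined. Set
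\[
\Inf_z:=\PP(F(\omega)\neq F(\omega^z)),\qquad\Rev_z(\mathcal T):=\PP(\mathcal T\text{ reveals }\omega_z).
\]
O'Donnell, Saks, Schramm and Servedio \cite{OSSS} proved that
\begin{equation}\label{eq:osss}
\mathrm{Var}(F)\leq\sum_z\Rev_z(\mathcal T)\,\Inf_z.
\end{equation}
For variables with values in a general probability space, see \cite{DRTVoronoi}. The function $F$ need not be monotone.

\section{Proof of Theorem \ref{thm}}\label{sec:proof}

Fix $n\geq1$, and let $N>4n$. A \emph{crossing} of a packing $A$ is a path of particles of $A$, consecutive ones in contact, from the cell $0$ to a cell $z$ with $\|z\|\geq n$. Let $f(A)$ be the indicator that $A$ has a crossing. We apply \eqref{eq:osss} to $F(\omega):=f(A_t(\omega))$. Until Section \ref{sec:ode}, the quantities $\theta_k=\theta_k(t)$ refer to the torus. We set $\theta_0:=1$ and
\[
S_n:=\sum_{k=0}^{n-1}\theta_k.
\]

\subsection{Exploration algorithm}

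To \emph{resolve} a cell $y$, we first reveal $\omega_y$. Whenever we find an arrival that lies on a chain ending in $y$, we reveal the arrivals in all neighbours of its cell. When this procedure stops, we have found all chains that end in $y$, so we know the particles of $A_t$ in $y$. If the procedure reveals $\omega_z$ for some $z\neq y$, then a chain of length $\|y-z\|$ ends in $y$.

For $1\leq k\leq n$, the decision tree $\mathcal T_k$ starts by resolving all cells of the sphere $\partial_k:=\{y:\|y\|=k\}$. It then looks for an unresolved cell that neighbours the cell of a particle already known to be connected to $\partial_k$ in $A_t$. It resolves the first such cell in a fixed order, and repeats until there is none left. At that point it knows all clusters that meet $\partial_k$. Every crossing has a particle in $\partial_k$, so $\mathcal T_k$ determines $F$.

\subsection{Bound on the revealment}

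Let $E_{y,k}$ be the event that $y\in\partial_k$, or that some cluster meets both $\partial_k$ and a neighbour of $y$. The tree $\mathcal T_k$ resolves $y$ only if $E_{y,k}$ occurs. This event depends only on $A_t$, so \eqref{eq:condchain} gives
\[
\Rev_z(\mathcal T_k)\leq\sum_y\PP(E_{y,k})\,\frac{(3^d\lambda T)^{\|y-z\|}}{\|y-z\|!}.
\]
Let $i:=\big|\|y\|-k\big|$. By translation invariance, $\PP(E_{y,k})\leq3^d\theta_{\max\{i-1,0\}}$. As $k$ runs from $1$ to $n$, each value of $i$ occurs at most twice. Since $\theta_i$ is nonincreasing in $i$, it follows that $\sum_{k=1}^n\PP(E_{y,k})\leq4\cdot3^dS_n$. Summing over $y$, we obtain for every $z$
\begin{equation}\label{eq:rev}
\sum_{k=1}^n\Rev_z(\mathcal T_k)\leq CS_n.
\end{equation}

\subsection{Bound on the influences}

A particle $a$ is \emph{pivotal} for a packing $A$ if it fits in $A$, $f(A)=0$ and $f(A\cup\{a\})=1$. Let
\[
\Piv_y:=\E\big[\mu\{a\text{ in the cell }y\::\:a\text{ is pivotal for }A_t\}\big].
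\]
Since $f$ is increasing in the packing, the forward equation of the jump process gives
\begin{equation}\label{eq:russo}
\theta_n'(t)=\E\int r(a,A_t)\big(f(A_t\cup\{a\})-f(A_t)\big)\,\mu(\dd a)\geq r_0\sum_y\Piv_y.
\end{equation}
We will bound $\sum_z\Inf_z$ by a multiple of this sum. The first step is the length--width inequality \cite{MS}, in the form that we need.

\begin{lem}\label{lem:lw}
Let $B\subseteq A$ be packings with $f(B)=0$ and $f(A)=1$, and suppose that $|A\setminus B|\leq k^2$ for an integer $k\geq 1$. Then there exists $P\subseteq A\setminus B$ with $|P|\leq k$, such that $f(B\cup P)=1$ or $f(A\setminus P)=0$.
\end{lem}

\begin{proof}
Let the cost of a path in $A$ be its number of particles in $A\setminus B$. If some crossing has cost at most $k$, let $P$ be the set of these particles. Then $f(B\cup P)=1$.

Otherwise, let $\tau(a)$ be the least cost of a path from the cell $0$ to $a$, and set $P_i:=\{a\in A\setminus B:\tau(a)=i\}$ for $1\leq i\leq k$. Follow any crossing. At its first particle, $\tau$ is $1$ if that particle lies in $A\setminus B$, and $0$ otherwise. After that, $\tau$ increases by at most one per step, and only on entering a particle of $A\setminus B$. At the last particle it exceeds $k$. Hence every crossing meets $P_i$, that is, $f(A\setminus P_i)=0$. The sets $P_1,\dots,P_k$ are disjoint, so one of them has at most $k$ elements.
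\end{proof}

The second step turns a small set of particles that changes $f$ into a single pivotal particle. Let $U$ be a set of $v\geq1$ cells, and let $k\geq1$. We call a set of particles \emph{small} if it has at most $k$ elements and all their cells lie in $U$. For a packing $B$, define
\[
J(B):=\one\{f(B)=0\}\,\Lambda\{P\::\:P\text{ is small, }P\text{ fits in }B,\ f(B\cup P)=1\}.
\]
Let $\mathrm{Cut}$ be the set of packings $A$ such that $f(A)=1$ and $f(A\setminus P)=0$ for some small $P\subseteq A$.

\begin{lem}\label{lem:surgery}
There exists a constant $C$, independent of $U$, $k$ and $n$, such that
\[
\PP(A_t\in\mathrm{Cut})+\E\sum_{\substack{D\subseteq A_t\\D\text{ small}}}J(A_t\setminus D)\leq(Cv)^{3k}\sum_{y\in U}\Piv_y.
\]
\end{lem}

\begin{proof}
We first sum over the possible sets $P$ in the definition of $\mathrm{Cut}$. By \eqref{eq:split} and Lemma \ref{lem:density}(1),
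\[
\PP(A_t\in\mathrm{Cut})\leq\gamma^k\int J(B)w(B)\,\Lambda(\dd B)=\gamma^k\,\E J(A_t).
\]
The small sets have $\Lambda$-measure at most $\sum_{i\leq k}v^i/i!\leq ev^k$. So the same argument gives
\[
\E\sum_{\substack{D\subseteq A_t\\D\text{ small}}}J(A_t\setminus D)\leq ev^k\gamma^k\,\E J(A_t).
\]

It remains to bound $\E J(A_t)$. Let $\pi(A)$ be the $\mu$-measure of the particles with cell in $U$ that are pivotal for $A$. In the integral defining $J(B)$, write $P=\{a_1,\dots,a_j\}$, and let $i$ be the first index with $f(B\cup\{a_1,\dots,a_i\})=1$. Then $a_i$ is pivotal for $B\cup D$, where $D:=\{a_1,\dots,a_{i-1}\}$. Integrating over $a_i,\dots,a_j$ and summing over $i\leq j\leq k$, we find
\[
J(B)\leq kv^k\int\pi(B\cup D)\,\one\{D\text{ is small and fits in }B\}\,\Lambda(\dd D).
\]
We multiply by $w(B)\leq\gamma^kw(B\cup D)$, integrate over $B$, and use \eqref{eq:split} from right to left. A packing has at most $(Kv+1)^k$ small subsets, so
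\[
\E J(A_t)\leq kv^k\gamma^k(Kv+1)^k\,\E\pi(A_t).
\]
Since $\E\pi(A_t)=\sum_{y\in U}\Piv_y$, the lemma follows.
\end{proof}

We now combine these two steps with the bound on cascades.

\begin{lem}\label{lem:inf}
There exists a constant $C$, independent of $n$, such that $\sum_z\Inf_z\leq C\theta_n'(t)$.
\end{lem}

\begin{proof}
Fix $z$, and write $A:=A_t(\omega)$ and $A':=A_t(\omega^z)$. The pair $(\omega,\omega^z)$ is exchangeable, so
\[
\Inf_z=2\sum_{m\geq1}\PP\big(f(A)=0,\ f(A')=1,\ |W_z|=m\big).
\]
Fix $m$. We define small sets, $J$ and $\mathrm{Cut}$ using
\[
U:=\{y:\|y-z\|\leq m\},\qquad k_0:=\lceil\sqrt{Km}\,\rceil,\qquad k:=3^dKk_0.
\]
Suppose that the event in the $m$-th term occurs, and let $B:=A\cap A'$. Then $f(B)=0$. By \eqref{eq:disagree}, the packings $A$ and $A'$ differ only in $W_z\subseteq U$, and $|A'\setminus B|\leq Km$. Lemma \ref{lem:lw} provides a set $P\subseteq A'\setminus A$ with $|P|\leq k_0$, for which one of the following two cases holds.

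\emph{Case 1: $f(A'\setminus P)=0$.} Then $A'\in\mathrm{Cut}$. We apply Lemma \ref{lem:cascade} with $j=0$ to $\omega^z$, which has the same law and the same set $W_z$ as $\omega$. It shows that this case has probability at most
\[
Ce^{-\alpha m}\,\PP(A_t\in\mathrm{Cut}).
\]

\emph{Case 2: $f(B\cup P)=1$.} Let $D$ be the set of particles of $A\setminus A'$ that are close to a particle of $P$. Then $|D|\leq3^dK|P|\leq k$, so $D$ is small.

We check that $P$ fits in $A\setminus D$. The two sets are disjoint. Consider a set of pairwise close particles of $(A\setminus D)\cup P$. If it misses $P$, it is contained in $A$. If it meets $P$, it is contained in $A'$, by the choice of $D$. In neither case is it forbidden.

Furthermore, $f(A\setminus D)=0$, while $f((A\setminus D)\cup P)=1$ because $B\subseteq A\setminus D$. So $P$ is one of the sets measured by $J(A\setminus D)$. Finally, each particle of $P$ is brought by an arrival of $\omega^z$ and does not belong to $A$, so that this arrival is spare.

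We now take a union bound over the small sets $D\subseteq A$, over $j=|P|\leq k$, and over the sets of $j$ spare arrivals that bring such a set $P$. Each of these sets corresponds to $j!$ ordered tuples, which matches the factor $1/j!$ in $\Lambda$. By Lemma \ref{lem:cascade}, this case has probability at most
\[
C^{k+1}e^{-\alpha m}\,\E\sum_{\substack{D\subseteq A_t\\D\text{ small}}}J(A_t\setminus D).
\]

We add the two cases and apply Lemma \ref{lem:surgery}, with $v\leq(2m+1)^d$ and $k\leq C\sqrt m$. This gives
\[
\Inf_z\leq\sum_{m\geq1}e^{-\alpha m}(Cm)^{C\sqrt m}\sum_{y:\,\|y-z\|\leq m}\Piv_y.
\]
The series $\sum_m(2m+1)^de^{-\alpha m}(Cm)^{C\sqrt m}$ converges. Summing over $z$ and using \eqref{eq:russo} therefore proves the lemma.
\end{proof}

\subsection{Analysis of the differential inequality}\label{sec:ode}

We sum \eqref{eq:osss} over the trees $\mathcal T_1,\dots,\mathcal T_n$, and insert \eqref{eq:rev} and Lemma \ref{lem:inf}. The result is $n\theta_n(1-\theta_n)\leq CS_n\theta_n'$. With probability at least $e^{-T}$ there is no arrival in the cell $0$, so $1-\theta_n\geq e^{-T}$. Hence, on the torus,
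\[
\theta_n'(t)\geq c\,\frac{n}{S_n(t)}\,\theta_n(t),\qquad t\in[1/T,T].
\]
Since $S_n$ is nondecreasing in time, integration gives, for $1/T\leq s<t\leq T$,
\begin{equation}\label{eq:int}
\theta_n(s)\leq\exp\Big(-c(t-s)\frac n{S_n(t)}\Big),\qquad\frac{\theta_n(t)}n\geq c\int_s^t\frac{\theta_n(u)}{S_n(u)}\,\dd u.
\end{equation}
The existence of a crossing depends only on the packing in the cells with $\|z\|\leq n$. By \eqref{eq:chain}, the processes on the torus and on $\Z^d$ can be coupled to agree in these cells, with probability tending to $1$ as $N\to\infty$. The constant $c$ does not depend on $N$, so \eqref{eq:int} also holds on $\Z^d$. From here on we work on $\Z^d$.

We conclude as in \cite[Lemma 3.1]{DRT}. Note that $1\leq S_n\leq n$, and define
\[
\hat t:=\inf\Big\{t\::\:\limsup_{n\to\infty}\frac{\log S_n(t)}{\log n}=1\Big\}.
\]
By \eqref{eq:small}, we have $3^{-d}\leq\hat t\leq\infty$.

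Suppose that $0<t<\hat t$. Choose $t<t_1<t_2<\hat t$, and choose $T$ so that all three times lie in $[1/T,T]$. There exists $\delta>0$ such that $S_n(t_2)\leq n^{1-\delta}$ for large $n$. The first inequality in \eqref{eq:int} then gives $\theta_n(t_1)\leq\exp(-c(t_2-t_1)n^\delta)$ for large $n$, so that $S:=\sup_nS_n(t_1)$ is finite. A second application gives, for all $n\geq1$,
\[
\theta_n(t)\leq\exp\big(-c(t_1-t)n/S\big).
\]

Now suppose that $\hat t<\infty$. Let $T:=\max\{3^d,\hat t+1\}$, and let $\hat t<s<t\leq\hat t+1$. We have $\theta_k/S_k\geq\log(S_{k+1}/S_k)$ and $S_1=1$. Summing the second inequality in \eqref{eq:int} therefore yields
\[
\sum_{k=1}^n\frac{\theta_k(t)}k\geq c\int_s^t\log S_{n+1}(u)\,\dd u\geq c(t-s)\log S_{n+1}(s).
\]
After division by $\log n$, the left-hand side converges to $\theta(t)$, and the right-hand side has upper limit $c(t-s)$. Letting $s\downarrow\hat t$, we obtain $\theta(t)\geq c(t-\hat t)$.

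Together, these two bounds show that $\hat t=t_c$, and they prove both parts of the theorem.
\qed

\section{Proof of the Cluster Size Bound}\label{sec:cor}

Fix $t<t_c$, and tile $\Z^d$ by blocks of $L^d$ cells. We call a block $Q$ \emph{bad} if at least one of the following occurs:
\begin{enumerate}
\item a chain of length $L$ ends within distance $L$ of $Q$;
\item a particle of $A_t$ in a cell $y\in Q$ is connected to a particle at distance at least $L$ from $y$.
\end{enumerate}
The first event depends only on the arrivals within distance $2L$ of $Q$. If it fails, these arrivals determine the packing within distance $L$ of $Q$, and hence they determine the second event. So whether $Q$ is bad depends only on the arrivals within distance $2L$ of $Q$. By \eqref{eq:chain} and Theorem \ref{thm}, a block is bad with probability at most
\[
\varepsilon:=(3L)^d\frac{(3^dt)^L}{L!}+L^de^{-c_tL}.
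\]
We fix $L$ so large that $9^d\varepsilon^{1/9^d}\leq e^{-1}$.

Among any $h$ blocks, we can find at least $h/9^d$ whose $2L$-neighbourhoods are disjoint, and these are bad independently of each other. There are at most $9^{dh}$ connected sets of $h$ blocks that contain the block of the origin. The probability that one of these sets consists entirely of bad blocks is therefore at most $e^{-h}$.

Now consider a cluster with at least $n>K(2L)^d$ particles that meets the cell $0$. Its cells form a set of diameter at least $2L$, so each of its particles is connected to distance at least $L$. Hence all blocks that it meets are bad. These blocks form a connected set, and there are at least $n/(KL^d)$ of them. The probability that such a cluster exists is thus at most $\exp(-n/(KL^d))$. Smaller values of $n$ are covered by the constant $C$, and Corollary \ref{cor} follows.
\qed

\begin{thebibliography}{99}

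\bibitem{AB} M.~Aizenman and D.~J. Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.}, 108:489--526, 1987.

\bibitem{AG} M.~Aizenman and G.~Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.}, 63:817--835, 1991.

\bibitem{BBR} P.~Balister, B.~Bollob\'as, and O.~Riordan. Essential enhancements revisited. Preprint, 2014.

\bibitem{DP} C.~J.~E. Daniels and M.~D. Penrose. Percolation of even sites for enhanced random sequential adsorption. \emph{Stochastic Process. Appl.}, 127, 2017.

\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi, and V.~Tassion. Sharp phase transition for the random-cluster and Potts models via decision trees. \emph{Ann. of Math.}, 189:75--99, 2019.

\bibitem{DRTVoronoi} H.~Duminil-Copin, A.~Raoufi, and V.~Tassion. Exponential decay of connection probabilities for subcritical Voronoi percolation in $\R^d$. \emph{Probab. Theory Related Fields}, 173:479--490, 2019.

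\bibitem{Evans} J.~W. Evans. Random and cooperative sequential adsorption. \emph{Rev. Mod. Phys.}, 65:1281--1329, 1993.

\bibitem{HS} I.~Hartarsky and R.~W.~C. Silva. Sharpness of the phase transition for constrained-degree percolation. Preprint, 2025.

\bibitem{HW} M.~L. Huber and R.~L. Wolpert. Likelihood-based inference for Mat\'ern type-III repulsive point processes. \emph{Adv. in Appl. Probab.}, 41:958--977, 2009.

\bibitem{Menshikov} M.~V. Menshikov. Coincidence of critical points in percolation problems. \emph{Dokl. Akad. Nauk SSSR}, 288:1308--1311, 1986.

\bibitem{MS} E.~F. Moore and C.~E. Shannon. Reliable circuits using less reliable relays. \emph{J. Franklin Inst.}, 262:191--208, 281--297, 1956.

\bibitem{OSSS} R.~O'Donnell, M.~Saks, O.~Schramm, and R.~A. Servedio. Every decision tree has an influential variable. In \emph{46th IEEE Symposium on Foundations of Computer Science}, pages 31--39, 2005.

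\bibitem{Penrose} M.~D. Penrose. Random parking, sequential adsorption, and the jamming limit. \emph{Comm. Math. Phys.}, 218:153--176, 2001.

\bibitem{PR} M.~D. Penrose and T.~Rosoman. Percolation of even sites for random sequential adsorption. \emph{Stochastic Process. Appl.}, 122, 2012.

\end{thebibliography}

\end{document}
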